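\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\e}{\varepsilon}
\def\pf{\noindent{\bf Proof: \,}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
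\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large\bf Unitary vertex operator algebras of lattice type\\[1mm] and their modular categories}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The modular categories arising from orbifolds of lattice vertex operator algebras and their extensions are determined, and all of them are realized by unitary vertex operator algebras. For weakly group-theoretical categories of odd dimension the answer is an explicit list of parity conditions. These conditions hold if the dimension has at most two prime divisors, but they fail for an integral modular category of dimension $9087^2$.
\end{abstract}

\section{Introduction}

Unitary vertex operator algebras were studied by Dong and Lin \cite{DL}. They showed that lattice vertex operator algebras are unitary, and that unitarity passes to orbifolds and to certain simple current extensions. It is now known that the modules of a strongly rational unitary vertex operator algebra always form a unitary modular category \cite{O}. The converse is the reconstruction problem: does every unitary modular category arise in this way? In this paper we solve the problem for a large class of categories, and we find exactly how far lattices, orbifolds and extensions can reach.

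The known positive answers include the pointed categories, which come from lattices, and the twisted doubles of finite groups \cite{EG1}. Doubles of Tambara--Yamagami categories are treated in \cite{Bi}, \cite{EG2}, and the Haagerup case has recently been settled \cite{A}, \cite{DJX}. The natural class containing the first three families is that of the weakly group-theoretical categories \cite{ENO2}. These are built from finite groups, so one may expect orbifolds of lattice vertex operator algebras to account for all the integral ones.

We say that a strongly rational vertex operator algebra is of lattice type if it is a conformal extension of an orbifold $V_L^K$. Theorem \ref{main} determines the module categories of these algebras. A modular category occurs if and only if its core is a finite quadratic form $A$, with a group $\Gamma$ of isometries, such that $A$ and $\Gamma$ lift together to a positive definite even lattice. The vertex operator algebra can then be chosen unitary, and no cohomological invariant of the category causes an obstruction. The existence part is a special case of Theorem \ref{gauge}, which applies to any strongly rational unitary vertex operator algebra.

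For $\Gamma$ of odd order we decide when the lattice exists (Theorem \ref{odd}). As a result, every modular category of dimension $p^aq^b$, with $p,q$ odd primes, is the module category of a strongly rational unitary vertex operator algebra. In general there are parity obstructions, which come from positive definiteness through Artin reciprocity. The first of them appears for an isometry of order $39$. It gives unitary, integral, solvable modular categories which do not occur for any vertex operator algebra of lattice type, even as subcategories (Theorem \ref{example}). So the expectation above is false. This does not settle the reconstruction problem, since other vertex operator algebras might realize these categories. For $\Gamma$ of even order we reduce the question to lattices, but we do not give a complete list of obstructions.

Several ideas come from earlier work. Killing a cohomology class on a finite covering group is used for anomalies in \cite{WWW} and for twisted doubles in \cite{EG1}. The crossed categories attached to given lattice orbifolds are studied in \cite{GLM}. Our arithmetic follows the methods of equivariant Witt theory \cite{Dr}, \cite{ACH}. The way we link cyclotomic fields is that of Bayer-Fluckiger's obstruction group for isometries of unimodular lattices \cite{Ba}.

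Section 2 collects the facts we use. Section 3 constructs unitary vertex operator algebras for gauged categories. Section 4 characterizes the categories of lattice type. Section 5 gives the classification in odd dimension and the examples.

\section{Preliminaries}

A modular category is a non-degenerate braided fusion category over $\C$. Equivalences are braided and dimensions are Frobenius--Perron dimensions. A category of integer dimension is given its positive spherical structure.

First we recall some facts from \cite[Section 3]{DMNO}. Let $R$ be a connected \'etale algebra in a modular category $\cB$. The $R$-modules form a fusion category $\cB_R$. The local ones form a modular category $\cB_R^0$ of dimension $\dim\cB/(\dim R)^2$, and
\begin{equation}\label{center}
Z(\cB_R)\cong\cB\boxtimes(\cB_R^0)^{\rev}.
\end{equation}
We call $\cB_R^0$ a {\em condensate} of $\cB$. It is Witt equivalent to $\cB$, and a condensate of a condensate is a condensate.

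The next facts are in \cite[Sections 4, 5]{DGNO}. Let $G$ be a finite group. A {\em $G$-crossed extension} of a modular category $\cC$ is a faithfully graded braided $G$-crossed fusion category $\cF=\oplus_{g\in G}\cF_g$ with $\cF_1=\cC$. Its equivariantization $\cF^G$ is called a {\em $G$-gauging} of $\cC$. This is a modular category of dimension $|G|^2\dim\cC$. It contains $\Rep G$, whose centralizer is $\cC^G$. For a subgroup $S$ of $G$,
\begin{equation}\label{subgroup}
(\oplus_{s\in S}\cF_s)^S \ \text{ is the condensate of $\cF^G$ by } \Fun(G/S).
\end{equation}

Conversely, a modular category $\cD$ with a Tannakian subcategory $\Rep G$ is a $G$-gauging of its condensate $\cC$ by $\Fun(G)$. Let $\Gamma$ be the image of $G$ in the group $\Aut^{br}(\cC)$ of classes of braided autoequivalences. Then $\Rep G$ is a maximal Tannakian subcategory if and only if $\cC$ has no nontrivial $\Gamma$-stable Tannakian subcategory. In this case the pair $(\cC,\Gamma)$ depends only on $\cD$ and is called its {\em core}.

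\begin{theorem}[\cite{Na}]\label{natale}
The category underlying the core of a weakly group-theoretical modular category is either pointed or the product of a pointed category and an Ising category.
\end{theorem}

\begin{theorem}[{\cite[Theorem 7.12]{ENO1}}]\label{eno}
The $G$-crossed extensions of $\cC$ are classified by homotopy classes of maps from $BG$ to a connected $3$-type. The groups $\pi_1,\pi_2,\pi_3$ of this space are $\Aut^{br}(\cC)$, the group $\mathrm{Inv}(\cC)$ of invertible objects, and $\C^\times$. The induced map on $\pi_1$ is the action of $G$ on $\cC$.
\end{theorem}

A {\em metric group} is a finite abelian group $A$ with a quadratic form $q:A\to\Q/\Z$ whose bilinear form $b$ is non-degenerate. We write $A^-$ for $(A,-q)$. A subgroup $I$ is isotropic if $q(I)=0$, and Lagrangian if also $I=I^\perp$. The pointed modular categories are the categories $\cC(A)$ of metric groups, and $\Aut^{br}(\cC(A))=O(A)$. The connected \'etale algebras in $\cC(A)$ are the sums $\oplus_{x\in I}x$ with $I$ isotropic. If a group $\Gamma$ acts on $A$, we call $A$ {\em $\Gamma$-anisotropic} if it has no nonzero $\Gamma$-stable isotropic subgroup. Thus a pointed core is a pair $(A,\Gamma)$ with $\Gamma\subset O(A)$ and $A$ $\Gamma$-anisotropic.

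All lattices below are positive definite and even. The discriminant group $A_L=L^\circ/L$ is a metric group with $q(x)=(x,x)/2$, and every metric group is of this form \cite{Ni}.

\begin{definition}{\rm
Let $\Gamma\subset O(A)$. The pair $(A,\Gamma)$ is called {\em definite} if there are a lattice $L$ and an isometry $A_L\cong A$ such that every element of $\Gamma$ is induced by an element of $O(L)$.}
\end{definition}

\begin{lem}\label{glue}
Let $A$ be $\Gamma$-anisotropic, $L$ a lattice and $\Lambda\subset A_L\oplus A^-$ a Lagrangian subgroup. Assume that for each $\gamma\in\Gamma$ there is $\sigma\in O(L)$ with $(\sigma,\gamma)\Lambda=\Lambda$. Then $(A,\Gamma)$ is definite.
\end{lem}
\pf The subgroup $\Lambda\cap A$ is isotropic and $\Gamma$-stable, so it is zero. Set $J=\Lambda\cap A_L$. Since $\Lambda=\Lambda^\perp$, the projections of $\Lambda$ are $J^\perp$ and $A$. So $\Lambda$ defines an isometry $J^\perp/J\cong A$. The preimage $L'\subset L^\circ$ of $J$ is an even lattice with $A_{L'}=J^\perp/J$. Each $\sigma$ in the statement preserves $L'$ and induces $\gamma$.\qed

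\vskip0.25cm
A vertex operator algebra is strongly rational if it is simple, self-dual, of CFT type, rational and $C_2$-cofinite. Its module category $\Rep V$ is then modular \cite{H}, and $\Rep(V\otimes V')\cong\Rep V\boxtimes\Rep V'$.

\begin{theorem}\label{voa}
Let $V$ be strongly rational.

(1) If $K\subset\Aut(V)$ is finite, then $V^K$ is strongly rational (\cite{CM} for solvable $K$; see \cite[Theorem 1.1, Proposition 2.20]{SY} in general). The category $\Rep V^K$ is a $K$-gauging of $\Rep V$, where $K$ acts by twisting modules \cite{Mc}.

(2) A strongly rational conformal extension $U$ of $V$ is a connected \'etale algebra in $\Rep V$, and $\Rep U$ is the corresponding condensate \cite{HKL}, \cite{CKM}.

(3) If $V$ is unitary, then it is completely unitary \cite{O}. Hence every connected \'etale algebra in $\Rep V$ comes from a strongly rational unitary conformal extension of $V$ \cite{HKL}, \cite{CGGH}.
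\end{theorem}

An automorphism of a unitary vertex operator algebra is called unitary if it preserves the Hermitian form. It then commutes with the anti-linear involution \cite{CKLW}. So fixed points of groups of unitary automorphisms are unitary, and so are tensor products \cite[Propositions 2.6, 2.9]{DL}.

The lattice vertex operator algebra $V_L$ is strongly rational with $\Rep V_L\cong\cC(A_L)$, and it is unitary \cite[Theorem 4.12]{DL}. The lifts of the isometries of $L$ form a finite group $O(\hat L)$ of unitary automorphisms. The group $\Aut(V_L)$ is generated by $O(\hat L)$ and the inner automorphisms \cite{DN}. Hence every automorphism of $V_L$ acts on $A_L$ as some element of $O(L)$ does.

\section{Unitary vertex operator algebras for gauged categories}

In this section we show that a gauging of $\Rep V$ is realized as soon as its group of autoequivalences is realized on $V$. Let $\pi:H\to G$ be a surjection of finite groups and $\cF$ a $G$-crossed extension of $\cC$. Then $\pi^*\cF=\oplus_{h\in H}\cF_{\pi(h)}$ is an $H$-crossed extension of $\cC$. We write $(X,h)$ for an object $X\in\cF_{\pi(h)}$ placed in degree $h$. In Theorem \ref{eno}, passing to $\pi^*\cF$ is composition with $B\pi$.

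\begin{lem}\label{kill}
Let $\cF,\cF'$ be $G$-crossed extensions of $\cC$ with the same homomorphism $G\to\Aut^{br}(\cC)$. Then $\pi^*\cF\cong\pi^*\cF'$ for some surjection of finite groups $\pi:H\to G$.
\end{lem}
\pf Write $G$ as a quotient of a free profinite group $P$, and let $M$ be a torsion $G$-module. We have $H^i(P,M)=0$ for $i\geq2$. This group is the direct limit of the groups $H^i(H,M)$, where $H$ runs over the finite quotients of $P$ lying over $G$. So every class in $H^i(G,M)$, $i\geq 2$, vanishes on some such $H$.

The two classifying maps agree on $\pi_1$. The first obstruction to a homotopy between them lies in $H^2(G,\mathrm{Inv}(\cC))$, and it vanishes on some finite cover $G'$ of $G$. The only remaining obstruction lies in $H^3(G',\C^\times)=H^3(G',\Q/\Z)$, and it vanishes on a further finite cover.\qed

\begin{lem}\label{cond}
Let $\pi:H\to G$ be surjective and $\cF$ a $G$-crossed extension of $\cC$. Then

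(1) $(\pi^*\cF)^H$ is a condensate of $\cF^G\boxtimes Z(\Vect_H)$.

(2) $\cF^G$ is a condensate of $(\pi^*\cF)^H$.
\end{lem}
\pf We have $\cF^G\boxtimes Z(\Vect_H)=(\cF\boxtimes\Vect_H)^{G\times H}$. Then (1) is (\ref{subgroup}) for the subgroup $\{(\pi(h),h)\mid h\in H\}$.

For (2), let $N=\ker\pi$ and $R=\oplus_{n\in N}(\mathbf 1,n)$. Give $R$ the multiplication of $N$, and let $H$ act by conjugation. Then $R$ is a connected \'etale algebra in $(\pi^*\cF)^H$ of dimension $|N|$. For $Y=\oplus_gY_g$ in $\cF^G$ set
$$\tilde Y=\oplus_{h\in H}(Y_{\pi(h)},h).$$
This is an $H$-equivariant $R$-module, on which $R$ acts by shifting the degree. The double braiding with $(\mathbf 1,n)$ applies to $Y_{\pi(h)}$ the equivariant structure of an element of $N$. This is the identity, so $\tilde Y$ is local.

The functor $Y\mapsto\tilde Y$ is a braided tensor functor. It is fully faithful, because an $R$-linear map is determined by one component in each coset of $N$. Its source has dimension $|G|^2\dim\cC$, and its target has dimension $|H|^2\dim\cC/|N|^2$. These are equal, so it is an equivalence.\qed

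\vskip0.25cm
We come to the main result of this section.

\begin{theorem}\label{gauge}
Let $V$ be a strongly rational unitary vertex operator algebra and $K$ a finite group of unitary automorphisms of $V$. Let $\cD$ be a $G$-gauging of $\Rep V$ such that the image of $G$ in $\Aut^{br}(\Rep V)$ is contained in that of $K$. Then $\cD\cong\Rep U$ for a strongly rational unitary vertex operator algebra $U$. One can choose $U$ to be a conformal extension of a finite orbifold of $V\otimes V_{E_8}^{\otimes n}$ for some $n$.
\end{theorem}
\pf Replacing $K$ by a subgroup, we may assume that $K$ and $G$ have the same image $\Gamma$. Write $\cD=\cF^G$ and $\Rep V^K=(\cF')^K$. The fiber product $G\times_\Gamma K$ maps onto $G$ and onto $K$, and the pullbacks of $\cF$ and $\cF'$ to it satisfy the hypothesis of Lemma \ref{kill}. So there are a finite group $H$ and surjections $\pi:H\to G$, $\rho:H\to K$ with $\pi^*\cF\cong\rho^*\cF'$. By Lemma \ref{cond}, $\cD$ is a condensate of $\Rep V^K\boxtimes Z(\Vect_H)$.

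Set $m=|H|$, and let $H$ act on $E=V_{E_8}^{\otimes m}$ through its regular permutation representation. Since $\Rep E=\Vect$, we have $\Rep E^H=(\Vect_H^\omega)^H$ for some $\omega\in H^3(H,\C^\times)$. Apply (\ref{subgroup}) to the diagonal subgroup of $H^m$. As $m\omega=0$, we see that $Z(\Vect_H)$ is a condensate of $(\Rep E^H)^{\boxtimes m}$. Hence $\cD$ is a condensate of $\Rep W$, where
$$W=V^K\otimes(E^H)^{\otimes m}=(V\otimes E^{\otimes m})^{K\times H^m}.$$
The vertex operator algebra $W$ is strongly rational and unitary. The result follows from parts (2) and (3) of Theorem \ref{voa}.\qed

\vskip0.25cm
Affine vertex operator algebras of positive integer level are unitary \cite[Theorem 4.7]{DL}. Diagram automorphisms and permutations of equal tensor factors preserve the Hermitian form, so we obtain the following.

\begin{corollary}
Let $V$ be a tensor product of simple affine vertex operator algebras of positive integer levels. Let $G$ act on $\Rep V$ by diagram automorphisms and permutations of equal factors. Then every corresponding $G$-gauging is the module category of a strongly rational unitary vertex operator algebra.
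\end{corollary}

\section{Vertex operator algebras of lattice type}

In this section we prove that for lattices the condition in Theorem \ref{gauge} is also necessary.

\begin{definition}{\rm
A strongly rational vertex operator algebra is {\em of lattice type} if it contains $V_L^K$ as a conformal subalgebra, for some lattice $L$ and some finite subgroup $K\subset\Aut(V_L)$.}
\end{definition}

A connected \'etale algebra $Q$ in a modular category $\cB$ is Lagrangian if $(\dim Q)^2=\dim\cB$. For a fusion subcategory $\cE$, we write $Q\cap\cE$ for the largest subobject of $Q$ in $\cE$. It is again a connected \'etale algebra.

\begin{lem}\label{lagr}
Let $\cB$ be a $K$-gauging of $\cC(N)$ for a metric group $N$, and let $Q$ be a Lagrangian algebra in $\cB$. Let $\tilde Q$ be the image of $Q\cap\cC(N)^K$ in $\cC(N)$. Then the connected summands of $\tilde Q$ are permuted transitively by $K$, and each has the form $\oplus_{x\in\Lambda}x$ for a Lagrangian subgroup $\Lambda\subset N$.
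\end{lem}
\pf The algebra $\tilde Q$ is \'etale, so $\Hom(\mathbf 1,\tilde Q)\cong\C^t$, where $t$ is the number of its connected summands. The $K$-invariants of this space are $\Hom(\mathbf 1,Q)=\C$. So $K$ is transitive on the summands, and they correspond to isotropic subgroups of a common order $u$. With $\cE=\Rep K$ and its centralizer $\cE'=\cC(N)^K$, we have
$$\dim(Q\cap\cE)=t,\qquad\dim(Q\cap\cE')=tu.$$

Let $(s_{XY})$ be the unnormalized $S$-matrix of $\cB$. Let $d_X$ be the dimension of a simple object $X$, and $n_X$ its multiplicity in $Q$. Lagrangian algebras are modular invariant \cite{KR}, that is,
$$\sum_Xn_Xs_{XY}=\sqrt{\dim\cB}\;n_Y=|K|\sqrt{|N|}\;n_Y.$$
By \cite{Mu}, the sum $\sum_{Y\in\cE}d_Ys_{XY}$ equals $|K|d_X$ for $X\in\cE'$ and is zero otherwise. Multiply the displayed identity by $d_Y$ and sum over the simple objects $Y$ of $\cE$. This gives $|K|tu=|K|\sqrt{|N|}\,t$. Thus $u^2=|N|$.\qed

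\begin{proposition}\label{necessary}
Let $K\subset\Aut(V_L)$ be finite and $\cD$ a condensate of $\Rep V_L^K$. Then the core of $\cD$ is a pointed and definite pair $(A,\Gamma)$.
\end{proposition}
\pf The category $\cB=\Rep V_L^K$ is a gauging of a pointed category, so it is weakly group-theoretical. This property passes to quotients and subcategories \cite[Proposition 4.1]{ENO2}, and hence to $\cD$. The core of $\cD$ is Witt equivalent to $\cC(A_L)$, so its multiplicative central charge is an $8$th root of unity. That of an Ising category is a primitive $16$th root of unity. By Theorem \ref{natale} the core is pointed, say $(A,\Gamma)$.

Let $\Rep G\subset\cD$ be a maximal Tannakian subcategory defining the core. Regard $\Fun(G)$ as a connected \'etale algebra $R$ in $\cB$. Then $\cB_R^0=\cC(A)$. The group $G$ acts on $R$ by algebra automorphisms, and its action on $\cC(A)$ is by twisting modules. Let $Q$ be the image of the unit under the right adjoint of the forgetful functor $Z(\cB_R)\to\cB_R$. By (\ref{center}), $Q$ is a Lagrangian algebra in $\cB\boxtimes\cC(A)^{\rev}$.

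{\bf Claim:} $(\mathrm{id}\boxtimes g)(Q)\cong Q$ as algebras, for each $g\in G$.

Twisting by $g$ is a tensor autoequivalence of $\cB_R$. It commutes with the central functor $X\mapsto X\otimes R$ from $\cB$, and it restricts to $g$ on the local modules. So under (\ref{center}) the induced autoequivalence of $Z(\cB_R)$ is $\mathrm{id}\boxtimes g$. An autoequivalence of $Z(\cB_R)$ induced from $\cB_R$ commutes with the forgetful functor, and therefore preserves the algebra $Q$. This proves the claim.

Now $\cB\boxtimes\cC(A)^{\rev}$ is a $K$-gauging of $\cC(A_L\oplus A^-)$, where $K$ acts trivially on $A$. By Lemma \ref{lagr}, the algebra $Q$ determines a single $K$-orbit of Lagrangian subgroups of $A_L\oplus A^-$. Fix a member $\Lambda$ of this orbit. By the claim, the orbit is stable under $\Gamma$. So for each $\gamma\in\Gamma$ there is $k\in K$ with $(k,\gamma)\Lambda=\Lambda$. Since $k$ acts on $A_L$ as an element of $O(L)$, Lemma \ref{glue} shows that $(A,\Gamma)$ is definite.\qed

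\begin{theorem}\label{main}
For a modular category $\cD$ the following are equivalent:

(1) $\cD\cong\Rep U$ for a vertex operator algebra $U$ of lattice type.

(2) $\cD\cong\Rep U$ for a unitary vertex operator algebra $U$ of lattice type.

(3) The core of $\cD$ is pointed and definite.
\end{theorem}
\pf Clearly (2) implies (1). By Theorem \ref{voa}(2) and Proposition \ref{necessary}, (1) implies (3). Assume (3), and let $L$ be a lattice lifting the core $(A,\Gamma)$. Then $\cD$ is a gauging of $\Rep V_L$, and $\Gamma$ lies in the image of $O(\hat L)$. Theorem \ref{gauge} gives (2), since $V_L\otimes V_{E_8}^{\otimes n}$ is a lattice vertex operator algebra.\qed

\section{Classification in odd dimension}

It remains to decide which pairs $(A,\Gamma)$ are definite. We give necessary conditions for all $\Gamma$, and then show that they are sufficient when $|\Gamma|$ is odd.

\subsection{Parity invariants}

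For an integer $n\geq1$ and a prime $\ell$, let $n^{(\ell)}$ be the largest divisor of $n$ prime to $\ell$. A prime $\ell\mid n$ is {\em removable} if $-1$ is a power of $\ell$ modulo $n^{(\ell)}$. To remove it is to replace $n$ by $n^{(\ell)}$. A removable prime stays removable when another prime is removed. So removing primes for as long as possible leads to a divisor $r(n)$ of $n$ which does not depend on the choices made. We have $r(n)=1$ if $n$ is a prime power or twice a prime power. On the other hand $r(39)=39$, because $3$ has order $3$ modulo $13$ and $13\equiv1\pmod 3$.

\begin{definition}{\rm
Let $g\in O(A)$ and $r>1$. Define $\e_r(A,g)\in\Z/2\Z$ to be the number of composition factors $S$ of the $\Z[g]$-module $A$ such that the order $n$ of $g$ on $S$ satisfies $r(n)=r$.}
\end{definition}

The element $g$ has the same order on $S$ and on its dual $S^*$, and these have the same multiplicity in $A$. So only self-dual factors contribute to $\e_r$. If $I$ is a $g$-stable isotropic subgroup, then $A/I^\perp\cong I^*$, and hence
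\begin{equation}\label{reduce}
\e_r(I^\perp/I,g)=\e_r(A,g).
\end{equation}

For $n\geq3$, let $\zeta_n$ be a primitive $n$th root of unity. Set $K_n=\Q(\zeta_n)$ and $\cO_n=\Z[\zeta_n]$. Let $F_n$ be the maximal real subfield of $K_n$, and $\fd_n$ the different of $K_n$ over $\Q$. The extension $K_n/F_n$ is unramified at all finite primes, unless $n$ is a prime power or twice a prime power. Let $\fP$ be a prime of $\cO_n$ over $\ell$. Then $\zeta_n$ has order $n^{(\ell)}$ in $\cO_n/\fP$. This module is self-dual if and only if $\fP=\bar\fP$, that is, if and only if $-1$ is a power of $\ell$ modulo $n^{(\ell)}$. In that case $r(n^{(\ell)})=r(n)$.

For a totally positive algebraic integer $\delta\in F_n$, let $M(n,\delta)$ be $\cO_n$ with the form $\mathrm{Tr}_{K_n/\Q}(\delta x\bar y)$. This is a positive definite even lattice with the isometry $\zeta_n$. Its dual is $\delta^{-1}\fd_n^{-1}$, so
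\begin{equation}\label{mult}
\text{the multiplicity of $\cO_n/\fP$ in $A_{M(n,\delta)}$ is } v_\fP(\delta\fd_n).
\end{equation}

\begin{proposition}\label{parity}
Let $L$ be a lattice and $\sigma\in O(L)$. Then $\e_r(A_L,\sigma)=0$ for all $r>1$.
\end{proposition}
\pf The space $L\otimes\Q$ is an orthogonal sum of the $\pm1$-eigenspaces of $\sigma$ and of totally positive Hermitian spaces over fields $K_n$. Choosing orthogonal bases, we find a $\sigma$-stable sublattice of finite index which is an orthogonal sum of lattices $M(n,\delta)$ and lattices on which $\sigma=\pm1$. By (\ref{reduce}) it is enough to treat each summand. Those with $\sigma=\pm1$ contribute nothing, as $r(1)=r(2)=1$.

Consider $M(n,\delta)$. All self-dual factors of its discriminant group have invariant $r(n)$. So we may assume that $r(n)=r>1$, and we must show that $\sum_\fP v_\fP(\delta\fd_n)$ is even.

Since $r(n)>1$, the extension $K_n/F_n$ is unramified at all finite primes. Since $\delta$ is totally positive, Artin reciprocity shows that the sum of its valuations at the inert primes of $F_n$ is even. Each split prime contributes twice. So $\sum_\fP v_\fP(\delta)$ is even.

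The primes over a given $\ell\mid n$ all have the same exponent in $\fd_n$. Their number is the index of $\langle\ell\rangle$ in $(\Z/n^{(\ell)}\Z)^\times$. Suppose that this index is odd. Then $\langle\ell\rangle$ contains the Sylow $2$-subgroup, which is therefore cyclic. It follows that $\ell$ is removable and that $n^{(\ell)}$ is $1$, a prime power or twice a prime power. This gives $r(n)=1$, a contradiction. So $\sum_\fP v_\fP(\fd_n)$ is even as well.\qed

\subsection{Groups of odd order}

Let $H$ be a finite group. In the Grothendieck group of finite $\Z[H]$-modules, take the self-dual elements modulo those of the form $x+x^*$, and call the quotient $\cM(H)$. It is an $\F_2$-vector space with the self-dual simple modules as a basis. Restriction and induction are defined on it. A metric group $A$ with an action of $H$ has a class $[A]\in\cM(H)$, and $[I^\perp/I]=[A]$ for every stable isotropic subgroup $I$.

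The classes $[A_L]$ of lattices with an action of $H$ form a subspace $\cL(H)$. Induction preserves these subspaces, since lattices can be induced. The root lattice of type $A_{\ell-1}$ shows that $\cL(H)$ contains each trivial module $\Z/\ell\Z$.

\begin{lem}\label{cyclic}
Let $H=\langle g\rangle$ have odd order and act on a metric group $A$. If $\e_r(A,g)=0$ for all $r>1$, then $[A]\in\cL(H)$.
\end{lem}
\pf Let $n>1$ divide $|H|$, and let $g$ act on $\cO_n$ as $\zeta_n$. We say that the modules $\cO_n/\fP$ with $\fP=\bar\fP$ are attached to $n$. A nontrivial self-dual simple module is attached to the order of $g$ on it.

{\bf Claim:} Any two modules attached to $n$ are congruent modulo $\cL(H)$. If $n$ is a prime power, they lie in $\cL(H)$.

Write $K_n=F_n(\sqrt d)$. Let $\Sigma$ be a finite set of primes of $F_n$, of even size, none of which splits in $K_n$. By \cite[71:19]{OM} there is $\delta\in F_n^\times$ whose Hilbert symbol $(\delta,d)_v$ is $-1$ exactly for $v\in\Sigma$. As $d$ is totally negative, $\delta$ is totally positive. After multiplying by a square, it is integral. At an inert prime $v$, the valuation of $\delta$ is odd exactly when $v\in\Sigma$. At a ramified prime, its valuation in $K_n$ is even. By (\ref{mult}), the lattice $M(n,\delta)\oplus M(n,1)$ has class
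$$\sum_{\mathfrak p\in\Sigma,\ \mathfrak p\text{ inert}}[\cO_n/\mathfrak p\cO_n].$$
If $n$ is not a prime power, all non-split primes are inert, and we take for $\Sigma$ any two of them. If $n$ is a prime power, there is one ramified prime, whose residue module is trivial. We then take for $\Sigma$ this prime and any inert prime. This proves the claim.

Suppose that $\ell$ is removable from $n$ and $n^{(\ell)}>1$. For $\fP$ over $\ell$, the module $\cO_n/\fP$ is attached both to $n$ and to $n^{(\ell)}$. Now remove primes one at a time and use the claim. If $r(n)=1$, we pass through a prime power greater than $1$, so the modules attached to $n$ lie in $\cL(H)$. If $r(n)=r>1$, they are congruent to the modules attached to $r$, which are all congruent to each other. Since $\e_r(A,g)=0$, an even number of the self-dual factors of $A$ belong to each $r>1$. Hence $[A]\in\cL(H)$.\qed

\begin{lem}\label{trivial}
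Let $H$ have odd order and let $B$ be an $H$-anisotropic metric group with $[B]=0$. Then $H$ acts trivially on $B$.
\end{lem}
\pf Let $S\subset B$ be a simple submodule which is nontrivial or has odd order. If $b$ vanishes on $S$, then $q|_S$ is an $H$-invariant homomorphism with $2q=0$. In both cases it is zero, which contradicts anisotropy. So $b$ is non-degenerate on $S$, and $S$ is an orthogonal summand. Repeating this, we write $B$ as an orthogonal sum of simple modules and a $2$-group $B_0$ with no nontrivial simple submodule. Since $|H|$ is odd, $H$ acts trivially on $B_0$.

Suppose that a summand $S$ is nontrivial. As $[B]=0$, some other summand $S'$ is isomorphic to $S$ as a module. The form $b$ defines an adjoint involution $\lambda\mapsto\bar\lambda$ on the finite field $k=\mathrm{End}_H(S)$. If this involution were the identity, $S$ would be a self-dual absolutely simple $k[H]$-module. This is impossible, because the only real irreducible Brauer character of a group of odd order is the trivial one. So the norm $\lambda\mapsto\lambda\bar\lambda$ maps $k$ onto the fixed field of the involution.

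Identify $S'$ with $S$. The form on $S'$ is then $b(\mu x,y)$ for some $\mu=\bar\mu$ in $k$. Choose $\lambda$ with $\lambda\bar\lambda=-\mu$. Then $b$ vanishes on the nontrivial simple submodule $\{(\lambda x,x)\mid x\in S\}$ of $S\oplus S'$. This contradicts the first paragraph.\qed

\vskip0.25cm
We can now prove the classification.

\begin{theorem}\label{odd}
Let $\cD$ be a modular category with pointed core $(A,\Gamma)$, where $|\Gamma|$ is odd. This includes all weakly group-theoretical modular categories of odd dimension. Then $\cD$ is the module category of a unitary vertex operator algebra of lattice type if and only if
$$\e_r(A,g)=0\quad\text{for all } g\in\Gamma \text{ and all } r>1.$$
\end{theorem}
\pf The second sentence follows from Theorem \ref{natale}, since an Ising category has dimension $4$. By Theorem \ref{main} we have to decide when $(A,\Gamma)$ is definite. The condition is necessary by Proposition \ref{parity}.

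Assume the condition. By Artin's induction theorem there are integers $a_C$ with
$$|\Gamma|\cdot1=\sum_Ca_C\Ind_C^\Gamma1$$
as characters, where $C$ runs over the cyclic subgroups of $\Gamma$. Multiply this identity by the Brauer characters of the composition factors of $A$. Since $|\Gamma|$ is odd, we obtain
$$[A]=\sum_Ca_C\Ind_C^\Gamma[A|_C]\quad\text{in }\cM(\Gamma).$$
By Lemma \ref{cyclic} the right side lies in $\cL(\Gamma)$. So $[A]=[A_L]$ for a lattice $L$ with an action of $\Gamma$.

Let $I$ be a maximal $\Gamma$-stable isotropic subgroup of $A\oplus A_L^-$, and set $B=I^\perp/I$. Then $B$ is $\Gamma$-anisotropic and $[B]=0$. By Lemma \ref{trivial}, $\Gamma$ acts trivially on $B$. Choose a lattice $L_0$ with $A_{L_0}\cong B$, and let $\Gamma$ act trivially on it. The subgroup
$$\{(x,x+I)\mid x\in I^\perp\}\subset A\oplus A_L^-\oplus B^-$$
is $\Gamma$-stable and Lagrangian. It remains Lagrangian when the sign of the form is reversed, which turns the ambient group into $A_{L\oplus L_0}\oplus A^-$. By Lemma \ref{glue}, $(A,\Gamma)$ is definite.\qed

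\begin{corollary}\label{burnside}
Let $p,q$ be odd primes. Every modular category of dimension $p^aq^b$ is the module category of a strongly rational unitary vertex operator algebra.
\end{corollary}
\pf The category is solvable, and so weakly group-theoretical \cite[Theorem 1.6]{ENO2}. Let $(A,\Gamma)$ be its core. The order of $g\in\Gamma$ on a simple $\Z[g]$-module is prime to the characteristic of the module. So on each composition factor of $A$ it is a power of $p$ or a power of $q$. All the invariants $\e_r(A,g)$ therefore vanish.\qed

\vskip0.25cm
For example, Corollary \ref{burnside} applies to the centers of the non-group-theoretical fusion categories of dimension $pq^2$ found in \cite{JL}.

\subsection{Integral categories which are not of lattice type}

Let $p$ be one of the infinitely many primes with $p\equiv-1\pmod{39}$. Let $A=\F_{p^2}$, with $q(x)=x^{p+1}/p$, where the norm $x^{p+1}$ is viewed in $\Z/p\Z$. This metric group has no nonzero isotropic element. Choose an element $g\in\F_{p^2}^\times$ of order $39$. It has norm $1$, so $\Gamma=\langle g\rangle$ acts on $A$ by isometries.

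The obstructions to a $\Gamma$-crossed extension of $\cC(A)$ lie in $H^3(\Gamma,A)$ and $H^4(\Gamma,\C^\times)$, and both groups are zero. Let $\cD_p$ be any resulting gauging. It is solvable of dimension $(39p)^2$, and it is unitary by \cite{GHR}. The nontrivial elements of $\Gamma$ have no nonzero fixed points on $A$, so the simple objects of $\cD_p$ have dimensions $1$, $39$ and $p$. In particular $\cD_p$ is integral. For $p=233$ it has dimension $9087^2$ and $2913$ simple objects.

\begin{theorem}\label{example}
There is no vertex operator algebra $U$ of lattice type such that $\Rep U$ has a fusion subcategory equivalent to $\cD_p$.
\end{theorem}
\pf Suppose that there is one, with $U\supset V_L^K$. Since $\cD_p$ is modular, $\Rep U\cong\cD_p\boxtimes\cD'$ for a modular category $\cD'$ \cite{Mu}. Both $\Rep U$ and $\cD_p$ are Witt equivalent to pointed categories, and hence so is $\cD'$. The completely anisotropic representative of a Witt class is unique \cite[Theorem 5.13]{DMNO}. So $\cD'$ has a condensate $\cC(B)$, where $B$ has no nonzero isotropic element. Then $\cD_p\boxtimes\cC(B)$ is a condensate of $\Rep V_L^K$.

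The map $g-1$ is invertible on $A$ and zero on $B$. So a $\Gamma$-stable subgroup of $A\oplus B$ is the sum of its intersections with $A$ and $B$. Hence $A\oplus B$ is $\Gamma$-anisotropic, and $(A\oplus B,\Gamma)$ is the core of $\cD_p\boxtimes\cC(B)$. By Propositions \ref{necessary} and \ref{parity}, $\e_{39}(A\oplus B,g)=0$.

On the other hand $39\nmid p-1$, so $A$ is a simple $\Z[g]$-module, on which $g$ has order $39$. The factors of $B$ are trivial. Since $r(39)=39$, we get $\e_{39}(A\oplus B,g)=1$, a contradiction.\qed

\begin{remark}{\rm
By Corollary \ref{burnside}, the gaugings of $\cC(A)$ by the subgroups of orders $3$ and $13$ of $\Gamma$ are realized by unitary vertex operator algebras of lattice type. Only the two symmetries together are obstructed. We do not know whether $\cD_{233}$ is the module category of any vertex operator algebra. If the reconstruction problem has a positive answer, there are unitary vertex operator algebras with integral, solvable module categories which are not of lattice type.}
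\end{remark}

\end{document}
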